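\documentclass[11pt]{amsart}

\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[T1]{fontenc}

\def\CC{\mathbb{C}}
\def\RR{\mathbb{R}}
\def\DD{\mathbb{D}}
\def\NN{\mathbb{N}}
\def\TT{\mathbb{T}}
\def\CPD{\overline{\mathbb{P}}}
\def\PP{\mathcal{P}}
\def\eps{\varepsilon}
\def\dbar{\overline{\partial}}
\def\LOC{L^1_{\mathrm{loc}}}
\DeclareMathOperator{\Prob}{Prob}

\newtheoremstyle{remarkstyle}{}{}{}{}{\bf}{.}{ }{}

\newtheorem{THE}{Theorem}[section]
\newtheorem{LEM}[THE]{Lemma}
\newtheorem{OBS}[THE]{Observation}

\theoremstyle{remarkstyle}
\newtheorem{RM}[THE]{Remark}
\newtheorem*{DEF}{Definition}
\newtheorem*{AS}{Assumption}

\begin{document}

\title[A minimax principle and $*$-products]{A minimax principle for plurisubharmonic functions and the growth and zeros of $*$-products}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Minimum principle, Hadamard product, indicator, zeros of derivatives, random polynomials}
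\subjclass[2020]{Primary: 32U05, 30C15; Secondary: 32A15, 32F10, 60B10}

\begin{abstract}
We prove a version of Kiselman's minimum principle which requires no symmetry.
If a Stein manifold is fibred into manifolds of complex dimension $n$, then the minimax of a plurisubharmonic function over a family of $n$-dimensional homology classes of the fibres is plurisubharmonic on the base.
Next, we show that such a minimax is the exact answer to two problems.
It is the sharp bound for the indicator of the Hadamard product of entire functions in $\CC^N$.
It also gives the limit distribution of the zeros of the $m$-th derivative of a polynomial with $n$ independent, identically distributed zeros, for an arbitrary distribution in the plane and $m/n\to t\in[0,1)$.
\end{abstract}

\maketitle

\section{Introduction}

The Hadamard product, or $*$-product, of power series in $N$ variables is
$$\Bigl(\sum_{\alpha\in\NN^N}f_\alpha z^\alpha\Bigr)*\Bigl(\sum_{\alpha\in\NN^N}g_\alpha z^\alpha\Bigr):=\sum_{\alpha\in\NN^N}f_\alpha g_\alpha z^\alpha.$$
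It can be written as a contour integral, and the choice of the contour is the main device of the theory, from Hadamard's multiplication theorem (see the survey \cite{render}) to its homological versions in one variable (\cite{dubussy}, \cite{convolution}).
Zaj\k{a}c \cite{zajac1}, \cite{zajac2} computed, for certain Runge domains $D,G\subset\CC^N$, the largest domain $D*G$ to which all products of functions holomorphic on $D$ and $G$ extend.
His theorem on the multiplier $(1-z_1-z_2)^{-2}$, \cite[Theorem 4.1]{zajac2}, says that deforming the contour is the best one can do: the products extend exactly as long as a certain plane set separates $0$ and $\infty$.

Here we ask the same question about sizes in place of domains.
If $|f|\leq e^{k\varphi}$ and $|g|\leq e^{k\psi}$, where $\varphi$, $\psi$ are plurisubharmonic and $k$ is large, then the best contour bounds $k^{-1}\log|f*g|$ asymptotically by
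\begin{equation}\label{eq_star}
(\varphi*\psi)(z):=\inf_\Gamma\ \max_{\zeta\in\Gamma}\ \bigl(\varphi(z\zeta)+\psi(1/\zeta)\bigr),
\end{equation}
where $\Gamma$ runs over the $N$-cycles in $(\CC\setminus\lbrace0\rbrace)^N$ which are not homologous to zero.
One expects a sharp bound to be plurisubharmonic, but an infimum of plurisubharmonic functions seldom is.
The classical exception is the minimum principle of Kiselman \cite{kiselman}, which needs invariance under a group acting on the variable of minimization.
So do its extensions by Loeb \cite{loeb} and by Ross and Witt Nystr\"om \cite{ross}; L\'arusson and Poletsky \cite{larusson} treat it by means of analytic discs.

Theorem \ref{th_minimax} shows that homology can take the place of the group.
The minimax over middle-dimensional cycles in a Stein family is always plurisubharmonic.
The theorem allows arbitrary coefficients, relative cycles, singular fibres and $q$-convex functions.
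Besides the principle of Kiselman it contains the lemma of Sj\"ostrand \cite[Section 3]{sjostrand} on non-degenerate saddle points, and the plurisubharmonicity of maxima over compact fibres known from Norguet and Siu \cite{norguet}.
The proof is topological and rests on the Morse theory of Andreotti and Narasimhan \cite{andreotti}.

The other two sections show that the minimax is attained.
In Section \ref{sect_growth} we prove this for periods of holomorphic forms (Theorem \ref{th_periods}) and deduce that $\varphi*\psi$ is the sharp bound for the indicator of $f*g$, in every dimension and for all indicators $\varphi$, $\psi$ (Theorem \ref{th_indicator}).
The use of weights $k\varphi$ with $k\to\infty$ is in the spirit of Berndtsson's approach \cite{berndtsson} to the minimum principle.

Section \ref{sect_zeros} concerns the multiplier $z^m(1-z)^{-m-1}$, which sends a polynomial $P$ to $z^mP^{(m)}/m!$.
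Let $P$ have $n$ independent zeros with a common law $\mu$.
Kabluchko \cite{kabluchko} proved the conjecture of Pemantle and Rivin that the zeros of $P'$ are again distributed according to $\mu$ as $n\to\infty$.
This was extended to $P^{(m)}$ for $m\leq\log n/(5\log\log n)$ in \cite{michelen}, and for $m=o(n/\log n)$ and large classes of laws in \cite{angst}.
When $m/n\to t>0$ the distribution changes.
The limit is known for real zeros \cite{hoskins}, and it was found for powers of a fixed polynomial by the saddle point method \cite{bogvad}.
For rotation invariant $\mu$ it was predicted by O'Rourke and Steinerberger \cite{orourke}.
Hoskins and Kabluchko \cite{hoskins} made the prediction explicit and confirmed its analogue for independent coefficients.
Theorem \ref{th_zeros} determines the limit for every $\mu$ and every $t\in[0,1)$: its potential is a minimax over the loops separating $0$ and $\infty$.
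We are not aware of an earlier description for a general law.
The convergence is proved in probability, and we do not know whether it is always almost sure.

\section{Preliminaries}

We write $\DD$ for the unit disc, $\TT$ for the unit circle, $\CC_*$ for $\CC\setminus\lbrace0\rbrace$ and $\CPD_N(r)$ for the closed polydisc of radius $r$ about the origin.
Products and inverses of points are taken coordinate-wise.
Manifolds are second countable and of pure dimension.
The constant $-\infty$ counts as plurisubharmonic.
A maximum over a chain is the maximum over its support.
The coefficient of $\zeta^j$ in a polynomial $S$ is $[\zeta^j]S$.
The letter $C$ stands for constants which do not depend on the large parameter at hand.

For a function $u$ on $\CC^N$ put $u^\eps(w):=\sup_{|w'-w|\leq\eps}u(w')$.
If $u\not\equiv-\infty$ is plurisubharmonic, then $u^\eps$ is plurisubharmonic, and it is continuous because it is convex in $\log\eps$.
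We also put $\lambda(w):=\log(1+|w|^2)$, so that $\lambda^\eps\leq\lambda+\eps$.

\subsection{Integral formula for the $*$-product}

An $N$-cycle $\Gamma$ in $\CC_*^N$ with integer coefficients is homologous to $q\TT^N$ for an integer $q$.
We call it \emph{essential} if $q\neq0$.
If it is piecewise smooth and $f$, $g$ are entire, then
\begin{equation}\label{eq_integral}
q\,(f*g)(z)=\frac1{(2\pi i)^N}\int_\Gamma f(z\zeta)\,g(1/\zeta)\,\frac{d\zeta_1}{\zeta_1}\wedge\ldots\wedge\frac{d\zeta_N}{\zeta_N}.
\end{equation}
A \emph{separating loop} is a smooth Jordan curve in $\CC_*$ which surrounds the origin.
An open subset of $\CC_*$ contains an essential cycle if and only if it contains a separating loop.

\subsection{Cohomology with compact supports}

Coefficients lie in a fixed abelian group $A$.
The following facts can be found in \cite[Chapters II, IV, V]{bredon}.
If $Z$ is a closed subset of a complex manifold $M$, then
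\begin{equation}\label{eq_duality}
H^j_c(Z)\cong H_{2\dim M-j}(M,M\setminus Z),
\end{equation}
compatibly with shrinking $Z$ and with orientation preserving open embeddings.
A continuous map $\pi:Z\to Y$ of locally compact Hausdorff spaces defines sheaves $R^j\pi_!A$ on $Y$ with stalks $H^j_c(\pi^{-1}(y))$.
Restriction to a closed subset of $Z$ induces morphisms of these sheaves.
If $R^j\pi_!A=0$ for $j<q$, then the Leray spectral sequence gives
\begin{equation}\label{eq_leray}
H^q_c(Z)\cong H^0_c(Y,R^q\pi_!A).
\end{equation}

\subsection{Estimates for subharmonic and holomorphic functions}

If $\phi$ is plurisubharmonic on a pseudoconvex open set, $\dbar\alpha=0$ and the right hand side below is finite, then by \cite[Theorem 4.4.2]{hormander1} the equation $\dbar v=\alpha$ has a solution with
\begin{equation}\label{eq_hormander}
\int|v|^2e^{-\phi-2\lambda}\leq\int|\alpha|^2e^{-\phi}.
\end{equation}

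A sequence of subharmonic functions on a domain, locally uniformly bounded above, either tends to $-\infty$ locally uniformly or has a subsequence converging in $\LOC$ to a subharmonic function.
If $v_n\to v$ in $\LOC$, then $\limsup v_n=v$ almost everywhere and $\limsup\max_Kv_n\leq\max_Kv$ for compact $K$ \cite[Theorems 3.2.12, 3.2.13]{hormander2}.
We refer to this as the Hartogs lemma.

Finally, let $v\leq M$ be subharmonic in the disc $|\zeta-\zeta_0|<\rho$, let $c\leq M$, and assume that $v\leq c$ at some point of every circle $|\zeta-\zeta_0|=r$, $0\leq r<\rho$.
The Beurling--Nevanlinna theorem \cite[Section 4.5]{ransford} implies that
\begin{equation}\label{eq_beurling}
v(\zeta)\leq c+2(M-c)\sqrt{|\zeta-\zeta_0|/\rho}.
\end{equation}

\section{The minimax principle for families of cycles}\label{sect_minimax}

This section leads to Theorem \ref{th_minimax}.
Only its case $p=0$, $a=-\infty$ is needed later.

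\begin{AS}
In this section $\pi:X\to Y$ is a holomorphic map of complex manifolds, $X_y:=\pi^{-1}(y)$, $n:=\dim X-\dim Y$, and $0\leq p\leq n$ is an integer.
\end{AS}

\begin{DEF}
Let $\PP_p(X)$ be the set of pointwise limits of decreasing sequences of smooth exhaustion functions on $X$ whose Levi forms have at least $\dim X-p$ positive eigenvalues at every point.
\end{DEF}

\begin{OBS}\label{obs_class}
\textnormal{(a)} If $X$ is Stein, then every plurisubharmonic function on $X$ belongs to $\PP_0(X)$.

\textnormal{(b)} If $u\in\PP_p(X)$, $\Omega\subset Y$ is a Stein open set and $h$ is a bounded pluriharmonic function on $\Omega$, then $u-h\circ\pi\in\PP_p(\pi^{-1}(\Omega))$.
\end{OBS}

\begin{proof}
In (a) the function is a decreasing limit of smooth plurisubharmonic functions $u_j$, by \cite[Theorem 5.5]{fornaess}.
Take $\log(e^{u_j}+1/j)+\theta/j$, where $\theta\geq0$ is a smooth strictly plurisubharmonic exhaustion of $X$.
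In (b) let $u_j$ be a sequence from the definition, let $\theta$ be such an exhaustion of $\Omega$, and take $u_j-h\circ\pi+\theta\circ\pi/j$.
\end{proof}

\begin{DEF}
Let $u\in\PP_p(X)$, $a\in[-\infty,\infty)$ and $Z:=\lbrace u\geq a\rbrace$.
A \emph{family of $(n+p)$-cycles relative to the level $a$} is a section $\gamma$ of $R^{n-p}(\pi|_Z)_!A$ over $Y$.
Its value at $y$ is a class $\gamma_y\in H^{n-p}_c(X_y\cap Z)$, and we set
$$u_\gamma(y):=\inf\bigl\lbrace c>a:\ \gamma_y\text{ restricts to zero on }X_y\cap\lbrace u\geq c\rbrace\bigr\rbrace.$$
\end{DEF}

Let us explain this when $\pi$ is a submersion.
By \eqref{eq_duality}, $\gamma_y$ is an element of $H_{n+p}(X_y,X_y\cap\lbrace u<a\rbrace)$, which is $H_{n+p}(X_y)$ for $a=-\infty$.
It restricts to zero on $\lbrace u\geq c\rbrace$ exactly when it has a representative in $\lbrace u<c\rbrace$.
Thus
\begin{equation}\label{eq_minimax}
u_\gamma(y)=\max\Bigl\lbrace a,\ \inf_{\Gamma\in\gamma_y}\max_\Gamma u\Bigr\rbrace.
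\end{equation}
A cycle in one fibre can be carried to the nearby fibres by a smooth trivialization of $\pi$ near its support, and this defines a local section of the sheaf.
So every collection of classes $\gamma_y$ which is locally obtained in this way is a family.
In particular, for $X=Y\times F$ a fixed homology class of $F$ is a family.

\begin{LEM}\label{lem_morse}
If $M$ is a complex manifold and $v\in\PP_p(M)$, then $H^j_c(\lbrace v\geq0\rbrace)=0$ for $j<\dim M-p$.
\end{LEM}

\begin{proof}
By \eqref{eq_duality} we must show that $H_i(M,\lbrace v<0\rbrace)=0$ for $i>\dim M+p$.
Let $\Gamma$ be a relative $i$-cycle.
One of the smooth functions decreasing to $v$ is negative on the compact set $\partial\Gamma$.
Add a small positive constant to it and perturb it in the fine $\mathcal C^2$ topology.
We get a Morse exhaustion $w\geq v$, negative on $\partial\Gamma$, which has $0$ as a regular value and satisfies the same condition on the Levi form.

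At a critical point take a complex subspace of dimension $\dim M-p$ on which the Levi form is positive.
The real Hessian $H$ satisfies $H(\tau)+H(\sqrt{-1}\,\tau)>0$ for its non-zero vectors $\tau$, so $H$ has at least $\dim M-p$ positive eigenvalues.
Hence all indices are at most $\dim M+p$, and $H_i(M,\lbrace w\leq0\rbrace)=0$.
The same holds with $\lbrace w<0\rbrace$, which is contained in $\lbrace v<0\rbrace$.
So the class of $\Gamma$ is zero.
\end{proof}

\begin{LEM}\label{lem_slices}
Assume that $Y$ is open in $\CC^d$, $u\in\PP_p(X)$ and $h$ is the real part of a polynomial.
For $S\subset Y$ put $E_S:=\lbrace u\geq h\circ\pi\rbrace\cap\pi^{-1}(S)$.
If $\Omega\subset Y$ is a bounded pseudoconvex open set and $L$ is a complex affine subspace, then
$$H^j_c(E_{\Omega\cap L})=0\quad\text{for }j<n-p+\dim L.$$
\end{LEM}

\begin{proof}
For $L=\CC^d$ this is Lemma \ref{lem_morse} combined with Observation \ref{obs_class}(b).
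We continue by descending induction on $\dim L$.
Write $L=L'\cap\lbrace\ell=0\rbrace$, where $\ell$ is affine and $\dim L'=\dim L+1$.
The set $\Omega':=\Omega\setminus\lbrace\ell=0\rbrace$ is pseudoconvex, and there is an exact sequence
$$H^j_c(E_{\Omega\cap L'})\longrightarrow H^j_c(E_{\Omega\cap L})\longrightarrow H^{j+1}_c(E_{\Omega'\cap L'}).$$
For $j<n-p+\dim L$ both outer groups vanish by the inductive hypothesis.
\end{proof}

\begin{THE}\label{th_minimax}
If $u\in\PP_p(X)$ and $\gamma$ is a family of $(n+p)$-cycles relative to a level $a$, then $u_\gamma$ is plurisubharmonic on $Y$.
In particular, this holds whenever $X$ is Stein, $u$ is plurisubharmonic and $\gamma$ is a family of $n$-cycles.
\end{THE}

\begin{proof}
Every class $\gamma_y$ is supported in a compact set, on which $u$ is bounded above, so $u_\gamma<\infty$.
For fixed $c>a$ the restrictions of the $\gamma_y$ to $\lbrace u\geq c\rbrace$ form a section of a sheaf, and the set where a section vanishes is open.
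Hence $u_\gamma$ is upper semicontinuous.

By Observation \ref{obs_class}(b) we may assume that $Y$ is a ball in $\CC^d$.
Let $\Delta\subset\subset Y$ be a disc in a complex line $L$, and let $h$ be the real part of a polynomial with $u_\gamma<h$ on $\partial\Delta$.
It suffices to show that $u_\gamma\leq h$ on $\Delta$.

As $u_\gamma\geq a$, we have $h>a$ on $\overline\Delta$.
So the set $E_\Delta$ from Lemma \ref{lem_slices} is closed in $Z\cap\pi^{-1}(\Delta)$, and $\gamma$ restricts to a section $\gamma'$ of $\mathcal F:=R^{n-p}(\pi|_{E_\Delta})_!A$ over $\Delta$.
This section vanishes at the points where $u_\gamma<h$.
By upper semicontinuity its support is therefore compact.

Lemma \ref{lem_slices}, applied to points, gives $R^j(\pi|_{E_\Delta})_!A=0$ for $j<n-p$.
Applied to $L$ and a convex open set $\Omega$ with $\Omega\cap L=\Delta$, it gives $H^{n-p}_c(E_\Delta)=0$.
By \eqref{eq_leray}, $\mathcal F$ has no non-zero section with compact support.
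Thus $\gamma'=0$, which implies $u_\gamma\leq h$ on $\Delta$.
\end{proof}

\begin{RM}
The three results named in the introduction are obtained as follows.

(a) Let $X\subset Y\times\CC_*^n$ be a Stein open set with non-empty connected fibres, and let $X$ and $u$ be $\TT^n$-invariant.
The orbits in $X_y$ represent one non-zero class, and $u$ is constant on each of them.
Hence $u_\gamma(y)=\inf_{X_y}u$, which is Kiselman's principle.
The torus may be replaced by any compact connected Lie group acting on its complexification.

(b) Let $u$ be smooth and plurisubharmonic, and let $u(y_0,\cdot)$ have a non-degenerate critical point of signature $(n,n)$.
Take for $X$ a product of small balls, for $a$ a level slightly below the critical value, and for $\gamma$ the descending disc.
Every representative of $\gamma_y$ meets the ascending disc, so $u_\gamma(y)$ is the critical value of $u(y,\cdot)$.

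(c) If $\pi$ is proper and surjective, $p=n$ and $\gamma_y=1\in H^0(X_y)$, then $u_\gamma(y)=\max_{X_y}u$.
\end{RM}

\begin{RM}
For $p=0$ the dimension of the cycles cannot be lowered.
If $q<n$, the fibre is $\CC_*^q\times\CC^{n-q}$ and $u(y,w)=|w_n|^2+2\operatorname{Re}(yw_n)$, then the minimax over the class of $\TT^q$ equals $-|y|^2$.
\end{RM}

\section{Description of the growth of $f*g$ for entire functions}\label{sect_growth}

\begin{AS}
In this section $\varphi,\psi\not\equiv-\infty$ are plurisubharmonic functions on $\CC^N$.
\end{AS}

The function $\varphi*\psi$ is defined by \eqref{eq_star}, with $\Gamma$ running over the essential cycles.
An open subset of $\CC_*^N$ contains such a cycle if and only if it contains a cycle with complex coefficients homologous to $\TT^N$.
So $\varphi*\psi$ is of the form \eqref{eq_minimax} with $X=\CC^N\times\CC_*^N$ and $A=\CC$.
By Theorem \ref{th_minimax} it is plurisubharmonic.

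\begin{DEF}
Let $\rho>0$.
If an entire function $f$ satisfies $|f(w)|\leq Ce^{C|w|^\rho}$, then its \emph{indicator} with respect to $\rho$ is
$$h_f(w):=\limsup_{w'\to w}\ \limsup_{k\to\infty}\ k^{-1}\log|f(k^{1/\rho}w')|,$$
where $k$ is real.
It is plurisubharmonic and positively homogeneous of order $\rho$ (see \cite{lelong}).
If $\varphi$ is positively homogeneous of order $\rho$, we denote by $E_\varphi$ the space of all such $f$ with $h_f\leq\varphi$.
\end{DEF}

Choose continuous functions $\varphi_j$, positively homogeneous of order $\rho$, which decrease to $\varphi$, strictly on the unit sphere.
By the Hartogs lemma $E_\varphi$ consists of the entire functions for which all the norms $\|f\|_j:=\sup|f|e^{-\varphi_j}$ are finite.
It is thus a Fr\'echet space.

\begin{THE}\label{th_indicator}
Let $\varphi$, $\psi$ be positively homogeneous of orders $\rho_1,\rho_2>0$, and let $1/\rho=1/\rho_1+1/\rho_2$.
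For all $f\in E_\varphi$ and $g\in E_\psi$ the product $f*g$ has an indicator with respect to $\rho$, and
$$h_{f*g}\leq\varphi*\psi.$$
For $(f,g)$ outside a meagre subset of $E_\varphi\times E_\psi$ equality holds on all of $\CC^N$.
\end{THE}

\noindent
Some pairs must be excluded, since the product of an even and an odd function is zero.
The source of sharpness is the next theorem, according to which the estimate of a period by the best contour can never be improved.

\begin{THE}\label{th_periods}
Let $M$ be a closed complex submanifold of $\CC^d$ of dimension $n\geq1$, let $\gamma\in H_n(M;\CC)$, and let $u:\CC^d\to\RR$ be continuous and plurisubharmonic.
Take a compact set $K\subset\CC^d$ and a real number $c<\inf_{\Gamma\in\gamma}\max_\Gamma u$.
Then for every large $k$ there is a holomorphic $n$-form $\omega_k$ on $\CC^d$ such that
$$|\omega_k|\leq e^{ku}\text{ on }K\qquad\text{and}\qquad\int_\gamma\omega_k=e^{kc}.$$
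\end{THE}

\begin{proof}
Choose $c<c_1<c_2<\inf_{\Gamma\in\gamma}\max_\Gamma u$ and balls $B'\subset\subset B$ with $K\subset B'$.
The open set $W:=\lbrace u<c_2\rbrace$ is pseudoconvex, and $\gamma$ is not in the image of $H_n(M\cap W;\CC)$.
So some class in $H^n(M;\CC)$ takes the value $1$ on $\gamma$ and vanishes on $M\cap W$.
On Stein manifolds cohomology is computed by holomorphic forms, and such forms extend from closed submanifolds.
We obtain a holomorphic $n$-form $\omega$ on $\CC^d$ with $\int_\gamma\omega=1$ and a holomorphic $(n-1)$-form $\beta$ on $W$ such that $\omega-d\beta$ pulls back to zero on $M\cap W$.

The $n$-forms with zero pull-back to $M$ make a coherent sheaf, which is generated over $B$ by finitely many global sections $\eta_j$.
By Cartan's Theorem B we can write
$$\omega=\sum_jD_jb_j\quad\text{on }W\cap B,$$
where the sum is finite, the functions $b_j$ are holomorphic, and each $D_j$ is of the form $b\mapsto b\eta_j$ or $b\mapsto\partial(b\,dw_I)$ with $|I|=n-1$.
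Note that $\int_\gamma D_jb=0$ for entire $b$.

Let $\chi$ be a smooth function supported in $W$ and equal to $1$ near $\lbrace u\leq c_1\rbrace$.
By \eqref{eq_hormander} there are $v_j$ with $\dbar v_j=b_j\dbar\chi$ on $B'$ and $\int_{B'}|v_j|^2e^{-2ku}\leq Ce^{-2kc_1}$.
The functions $\chi b_j-v_j$ are holomorphic on $B'$, and so is the form
$$\omega':=\omega-\sum_jD_j(\chi b_j-v_j)=\omega''+\sum_jD_jv_j.$$
Here $\omega''$ is bounded, independent of $k$, and zero on $\lbrace u\leq c_1\rbrace$.
On $K$ the form $\omega'$ equals its convolution with a radial mollifier of small radius $\delta$.
Moving the derivatives from $v_j$ to the mollifier and using the Schwarz inequality, we get $|\omega'|\leq C_\delta e^{k(u^\delta-c_1)}$ on $K$.
For small $\delta$ and large $k$ this gives $|\omega'|<e^{k(u-c)}$ on $K$.
The inequality persists when the functions $\chi b_j-v_j$ are replaced by Taylor polynomials of high degree.
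After this replacement $\omega_k:=e^{kc}\omega'$ has the required properties.
\end{proof}

\begin{LEM}\label{lem_pairs}
Let $\varphi$, $\psi$ be finite and continuous, $z\in\CC_*^N$, $c<(\varphi*\psi)(z)$ and $\eps>0$.
For every large $k$ there are entire functions $f$, $g$ such that
$$|f|\leq e^{k(\varphi^\eps+\eps\lambda)},\qquad|g|\leq e^{k(\psi^\eps+\eps\lambda)},\qquad|(f*g)(z)|\geq e^{kc}.$$
\end{LEM}

\begin{proof}
Choose $c<c_1<c_2<(\varphi*\psi)(z)$.
We may assume that $\eps\leq1$ and $2\eps^2<c_1-c$.
Fix $r\geq1$ with $z\in\CPD_N(r)$, and a number $R>r+2$ to be specified below.

\smallskip
\textsc{Step 1:} We find polynomials $f_0$, $g_0$ with $|f_0|\leq e^{k\varphi}$, $|g_0|\leq e^{k\psi}$ on $\CPD_N(R)$ and $|(f_0*g_0)(z)|\geq e^{kc_1}$.

\smallskip
The map $\zeta\mapsto(z\zeta,1/\zeta)$ identifies $\CC_*^N$ with $M:=\lbrace(w,w')\in\CC^{2N}:ww'=z\rbrace$.
Apply Theorem \ref{th_periods} to the class of $\TT^N$, the function $u:=\varphi(w)+\psi(w')$, the set $\CPD_{2N}(2R)$ and the number $c_2$.
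Evaluate $\omega_k$ on the $N$ vector fields $w_j\,\partial/\partial w_j-w_j'\,\partial/\partial w'_j$, which correspond to $\zeta_j\,\partial/\partial\zeta_j$.
The result is an entire function $F$ with $|F|\leq Ce^{ku}$ on $\CPD_{2N}(2R)$, such that the mean of $F(z\zeta,1/\zeta)$ over $\TT^N$ has modulus at least $e^{kc_2}/C$.
The homogeneous part of $F$ of degree $l$ is at most $2^{-l}e^{Ck}$ on $\CPD_{2N}(R)$.
So, on this smaller polydisc, we keep both estimates after truncating $F$ at a degree $O(k)$.

The polynomials in $w$ of that degree form a space of dimension $O(k^N)$.
Norm it by the maximum of $|f|e^{-k\varphi}$ on $\CPD_N(R)$.
By Auerbach's lemma it has a basis $e_i$ with dual basis $e_i^*$, all of norm one.
Then $F=\sum_ie_i(w)g_i(w')$, where $g_i(w'):=e_i^*(F(\cdot,w'))$ satisfies $|g_i|\leq Ce^{k\psi}$ on $\CPD_N(R)$.
The mean considered above equals $\sum_i(e_i*g_i)(z)$.
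For large $k$ the largest term of this sum provides $f_0:=e_i$ and $g_0:=g_i/C$.

\smallskip
\textsc{Step 2:} We make the bounds global.

\smallskip
Let $\chi$ be a smooth function equal to $1$ on $\CPD_N(R-1)$ and supported in $\CPD_N(R)$.
By \eqref{eq_hormander} there is $v$ with $\dbar v=f_0\dbar\chi$ and
$$\int|v|^2e^{-2k\varphi-(k\eps+2)\lambda}\leq C(R-1)^{-2k\eps}.$$
The function $f_1:=\chi f_0-v$ is entire, and its integral with the same weight is at most $C$.
The mean value inequality on balls of radius $\eps$ gives, for $k\eps\geq2$,
$$|f_1|\leq Ce^{k(\varphi^\eps+\eps\lambda+\eps^2)}\text{ on }\CC^N,\qquad|f_1-f_0|\leq Ce^{kC_0}(R-1)^{-k\eps}\text{ on }\CPD_N(r).$$
Construct $g_1$ in the same way.
The constant $C_0$ does not depend on $R$, and we may take it larger than $\varphi$ and $\psi$ on $\CPD_N(r)$.
By \eqref{eq_integral},
$$|(f_1*g_1)(z)-(f_0*g_0)(z)|\leq Ce^{2kC_0}(R-1)^{-k\eps}.$$
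If $R$ was chosen so that $2C_0-\eps\log(R-1)<c_1$, this is at most $e^{kc_1}/2$ for large $k$.
It remains to divide $f_1$ and $g_1$ by $Ce^{k\eps^2}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th_indicator}]
\textsc{Step 1:} We prove the inequality.

\smallskip
The number $(f*g)(k^{1/\rho}z)$ is the value at $z$ of the product of $f(k^{1/\rho_1}\,\cdot\,)$ and $g(k^{1/\rho_2}\,\cdot\,)$.
So for every piecewise smooth essential cycle $\Gamma$ formula \eqref{eq_integral} yields
$$|(f*g)(k^{1/\rho}z)|\leq C_\Gamma\|f\|_j\|g\|_j\exp\Bigl(k\max_{\zeta\in\Gamma}\bigl(\varphi_j(z\zeta)+\psi_j(1/\zeta)\bigr)\Bigr).$$
Taking $\Gamma=\TT^N$ we see that the indicator exists.
Now let $k\to\infty$, then $j\to\infty$, and take the infimum over $\Gamma$.
As $\varphi*\psi$ is upper semicontinuous, we get $h_{f*g}\leq\varphi*\psi$.

\smallskip
\textsc{Step 2:} We show that, for $z\in\CC_*^N$ and $c<(\varphi*\psi)(z)$, the pairs with $h_{f*g}(z)<c$ form a meagre set.

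\smallskip
At each such pair the continuous bilinear forms $B_k(f,g):=e^{-kc}(f*g)(k^{1/\rho}z)$, $k=1,2,\ldots$, are bounded.
Suppose that these pairs form a non-meagre set.
Then the $B_k$ are uniformly bounded on a non-empty open set, and by bilinearity
\begin{equation}\label{eq_equicontinuous}
|B_k(f,g)|\leq C\|f\|_j\|g\|_j
\end{equation}
for some $j$ and all $k$, $f$, $g$.
Take $\eta>0$ with $c+3\eta<(\varphi*\psi)(z)$.
By continuity and homogeneity, $\varphi_{j+1}^{2\eps}+\eps\lambda\leq\varphi_{j+1}+o(1)(1+|w|^{\rho_1})$ uniformly as $\eps\to0$.
So for small $\eps$ we have $\varphi^{2\eps}+\eps\lambda\leq\varphi_j+\eta$, and likewise for $\psi$.

Apply Lemma \ref{lem_pairs} to $\varphi^\eps$, $\psi^\eps$ and the number $c+3\eta$; this is allowed because $\varphi^\eps*\psi^\eps\geq\varphi*\psi$.
From the resulting $f$, $g$ form
$$\tilde f(w):=e^{-k\eta}f(k^{-1/\rho_1}w),\qquad\tilde g(w):=e^{-k\eta}g(k^{-1/\rho_2}w).$$
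For fixed $k$ we have $\log|\tilde f|\leq\varphi^s+O(1+\lambda)$ with $s=2\eps k^{1/\rho_1}$, so $\tilde f\in E_\varphi$.
Similarly $\tilde g\in E_\psi$.
Moreover $\|\tilde f\|_j\leq1$, $\|\tilde g\|_j\leq1$ and $|B_k(\tilde f,\tilde g)|\geq e^{k\eta}$.
For large $k$ this contradicts \eqref{eq_equicontinuous}.

\smallskip
\textsc{Step 3:} We obtain the equality.

\smallskip
Apply Step 2 to a countable dense subset of $\lbrace(z,c)\in\CC_*^N\times\RR:c<(\varphi*\psi)(z)\rbrace$.
Since indicators are upper semicontinuous, all pairs outside a meagre set satisfy $h_{f*g}\geq\varphi*\psi$ on $\CC_*^N$.
Both functions are plurisubharmonic and they agree almost everywhere, so they are equal.
\end{proof}

\section{Description of the zeros of high derivatives for random polynomials}\label{sect_zeros}

For a probability measure $\nu$ on $\CC$ put
$$U_\nu(\zeta):=\int\log\frac{|\zeta-x|}{1+|x|}\,d\nu(x).$$
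This function is subharmonic, $\Delta U_\nu=2\pi\nu$ and $U_\nu\leq\log^+|\zeta|$.
The integrand is a bounded continuous function of $x$ with values in $L^1$ of any disc, so weak convergence $\nu_n\to\nu$ implies $U_{\nu_n}\to U_\nu$ in $\LOC$.

\begin{DEF}
For $t\in[0,1)$ let
$$V_{\nu,t}(z):=\inf_\Gamma\ \max_{\zeta\in\Gamma}\ \bigl(U_\nu(z+\zeta)-t\log|\zeta|\bigr),$$
where $\Gamma$ runs over the separating loops.
\end{DEF}

\noindent
By Theorem \ref{th_minimax} this function is subharmonic.
By the maximum principle and upper semicontinuity, $V_{\nu,0}=U_\nu$.

\begin{AS}
In this section $\mu$ is an arbitrary Borel probability measure on $\CC$, the random variables $\xi_1,\xi_2,\ldots$ are independent with law $\mu$, and
$$P_n(z):=\prod_{i=1}^n\frac{z-\xi_i}{1+|\xi_i|}.$$
\end{AS}

\begin{THE}\label{th_zeros}
Let $m=m(n)$ be non-negative integers with $m/n\to t\in[0,1)$.
Then
$$w_n:=\frac1n\log\Bigl|\frac{P_n^{(m)}}{m!}\Bigr|\longrightarrow V_{\mu,t}$$
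in $\LOC(\CC)$, in probability.
The normalized counting measures of the zeros of $P_n^{(m)}$ converge weakly, in probability, to the probability measure
$$\mu_t:=\frac{1}{2\pi(1-t)}\,\Delta V_{\mu,t}.$$
In particular, they converge to $\mu$ whenever $m=o(n)$.
\end{THE}

\begin{RM}
If $\mu$ is rotation invariant, then
$$V_{\mu,t}(z)=\inf_{r>|z|}\bigl(U_\mu(r)-t\log(r-|z|)\bigr).$$
Indeed, the circles $|z+\zeta|=r$ give one inequality, and the other holds because every separating loop meets the ray from $0$ in the direction of $z$.
Suppose that $t>0$ and that $F(r):=\mu(\lbrace|x|\leq r\rbrace)$ is continuous.
Since $rU_\mu'(r)=F(r)$, differentiation shows that, whenever $F(r)>t$, the disc of radius $r(1-t/F(r))$ about the origin has $\mu_t$-measure $(F(r)-t)/(1-t)$.
This is the law predicted in \cite{orourke} and \cite{hoskins}.
\end{RM}

Randomness cannot be dropped.
The zeros of $z^n-1$ are equidistributed on $\TT$, but the zeros of its derivatives all lie at the origin.
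We use two deterministic lemmas.
The first says that a coefficient which is much smaller than the minimax grows when a suitable zero is removed.
Its proof is an elementary case of the period relations of \cite{cho}.

\begin{LEM}\label{lem_coefficient}
Let $S(\zeta)=\prod_{i=1}^d(\zeta-x_i)/(1+|x_i|)$ with $x_i\in\CC_*$, and let $2\leq l\leq d-2$.
Assume that
$$\bigl|[\zeta^l]S\bigr|\leq B\qquad\text{and}\qquad\Bigl|[\zeta^{l-1}]\frac{S}{\zeta-x_i}\Bigr|\leq B\quad\text{for all }i.$$
If $\Lambda>0$ and the set $W:=\lbrace\zeta\in\CC_*:|S(\zeta)\zeta^{-l}|<\Lambda(|\zeta|+|\zeta|^{-1})\rbrace$ contains no separating loop, then
$$\Lambda\leq Cd^2(d+|\log\Lambda|)B$$
with an absolute constant $C$.
\end{LEM}

\begin{proof}
Write $G:=S\zeta^{-l}=G_-+G_+$, where $G_-$ is the principal part at $0$.
Consider the rational function
$$H:=G_-\frac{G'}{G}-G_-'=G_+'-G_+\frac{G'}{G}.$$
The first expression shows that $H(\infty)=0$ and gives the poles in $\CC_*$, while the second gives the pole at $0$.
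We find
$$H(\zeta)=\frac{l\,G_+(0)}{\zeta}+\sum_{i=1}^d\frac{G_-(x_i)}{\zeta-x_i}.$$
Here $G_+(0)=[\zeta^l]S$, and expanding $1/(\zeta-x_i)$ at the origin shows that $G_-(x_i)=-[\zeta^{l-1}](S/(\zeta-x_i))$.
The function $G_-/G$ equals $1$ at $0$ and $0$ at $\infty$, and its derivative is $-H/G$.
So for every path $\sigma$ from $0$ to $\infty$ avoiding the $x_i$,
\begin{equation}\label{eq_path}
1\leq B\int_\sigma\Bigl(\frac l{|\zeta|}+\sum_{i=1}^d\frac1{|\zeta-x_i|}\Bigr)\frac{|d\zeta|}{|G(\zeta)|}.
\end{equation}

We now choose $\sigma$.
After decreasing $\Lambda$ by a factor at most $2$, we may assume that it is a regular value of $|G|/(|\zeta|+|\zeta|^{-1})$.
As $2\leq l\leq d-2$, the set $W$ is relatively compact in $\CC_*$.
It is bounded by finitely many disjoint smooth Jordan curves, which lie on a real algebraic curve of degree $2d$.
None of them surrounds $0$, for otherwise a parallel curve in $W$ would do so.
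Let $\sigma$ follow the positive half-axis, except that on meeting an outermost boundary curve it runs along that curve to the last point which the curve has in common with the half-axis.
Then $\sigma$ avoids $W$.
By Crofton's formula its length inside any disc of radius $r$ is at most $Cdr$.
Consequently,
$$\frac1{|G(\zeta)|}\leq\frac{|\zeta|}{\Lambda(1+|\zeta|^2)}\quad\text{on }\sigma,\qquad\int_\sigma\frac{|d\zeta|}{1+|\zeta|^2}\leq Cd.$$

The term $l/|\zeta|$ thus contributes at most $Cd^2/\Lambda$ to the integral in \eqref{eq_path}.
Consider the term with $x=x_i$.
Where $|\zeta-x|\geq|x|/2$ we have $|\zeta|\leq3|\zeta-x|$, so this part of $\sigma$ contributes at most $Cd/\Lambda$.
On the remaining part
$$\Lambda\leq|G(\zeta)|\leq\frac{|\zeta-x|}{|x|}\max\lbrace|\zeta|,|\zeta|^{-1}\rbrace^d,$$
so $|\zeta-x|\geq|x|e^{-D}$ with $D:=|\log\Lambda|+d(1+|\log|x||)$.
This part is covered by $O(D)$ dyadic annuli about $x$, and each contributes at most $Cd|x|/(\Lambda(1+|x|^2))$.
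Since $|x|\,|\log|x||/(1+|x|^2)$ is bounded, the term contributes at most $Cd(d+|\log\Lambda|)/\Lambda$ altogether.
Summing over $i$ completes the proof.
\end{proof}

The second lemma says that the minimax cannot jump up in the limit.

\begin{LEM}\label{lem_loops}
Let $\nu_n\to\nu$ be weakly convergent probability measures on $\CC$, let $t_n\to t\in[0,1)$, $\eps_n\to0$ and $c\in\RR$.
Assume that separating loops $\Gamma_n$ satisfy
$$U_{\nu_n}(\zeta)-t_n\log|\zeta|\leq c+\eps_n\bigl|\log|\zeta|\bigr|,\qquad\zeta\in\Gamma_n.$$
Then the $\Gamma_n$ are uniformly bounded.
If moreover $t>0$ and $\nu(\lbrace0\rbrace)=0$, then $V_{\nu,t}(0)\leq c$.
\end{LEM}

\begin{proof}
We start with a claim.
Let $v_n$, $v$ be subharmonic on $\CC$ and non-positive on $\overline\DD$, let $v_n\to v$ in $\LOC(\CC_*)$, and assume that $\Delta v$ has no atom at $0$.
If $v_n\leq b+s\log|\zeta|$ on $\Gamma'_n\cap\overline\DD$ for separating loops $\Gamma'_n$ and constants $b\geq0$, $s>0$, then the $\Gamma'_n$ stay away from $0$.

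Take $\rho\in(0,1)$ with $b_\rho:=b+s\log\rho<0$, and suppose that $\Gamma'_n$ has a point $\zeta_n$ with $|\zeta_n|\leq\rho/100$.
If $\Gamma'_n\subset\rho\DD$, apply the maximum principle to $v_n-s\log|\zeta|$ between $\Gamma'_n$ and $\TT$.
It gives $v_n\leq b_\rho$ on $\rho\TT$, hence on $\rho\DD$.
Otherwise apply \eqref{eq_beurling} to the disc of radius $\rho/2$ about $\zeta_n$, with the bounds $0$ and $b_\rho$.
In both cases $v_n\leq b_\rho/2$ for $|\zeta|<\rho/100$.
If this happens for infinitely many $n$, then $v$ obeys the same bound.
That is impossible for small $\rho$, because the absence of an atom means that $\max_{r\TT}v/\log r\to0$ as $r\to0$.
The claim is proved.

Apply it to the inverted loops, with $s=(1-t)/2$ and
$$v_n(\zeta):=U_{\nu_n}(1/\zeta)+\log|\zeta|=\int\log\frac{|1-\zeta x|}{1+|x|}\,d\nu_n(x).$$
It follows that the $\Gamma_n$ are uniformly bounded.
Under the additional assumptions apply it also to $U_{\nu_n}$, with $s=t/2$.
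Then all $\Gamma_n$ lie in a compact subset of $\CC_*$, and their diameters are bounded below.

The functions $u_n:=U_{\nu_n}-t_n\log|\zeta|$ are subharmonic and locally uniformly bounded above on $\CC_*$.
Given $\eta>0$, inequality \eqref{eq_beurling} provides $r>0$ such that $u_n\leq c+\eta$ on the $r$-neighbourhood of $\Gamma_n$ for all large $n$.
Pass to a subsequence for which the $\Gamma_n$ converge in the Hausdorff metric.
For a large $n_0$ the $r/2$-neighbourhood of $\Gamma_{n_0}$ lies in the $r$-neighbourhoods of all later loops.
There the limit $U_\nu-t\log|\zeta|$ is at most $c+\eta$ almost everywhere, hence everywhere.
Thus $V_{\nu,t}(0)\leq c+\eta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th_zeros}]
Write $V:=V_{\mu,t}$.
The empirical measures $\hat\mu_n$ of $\xi_1,\ldots,\xi_n$ converge weakly to $\mu$ almost surely, and $\log|P_n|=nU_{\hat\mu_n}$.

\smallskip
\textsc{Step 1:} We show that almost surely $\limsup w_n\leq V$ on $\CC$.

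\smallskip
For a separating loop $\Gamma$ the Cauchy formula gives
$$w_n(z)\leq\max_{\zeta\in\Gamma}\Bigl(U_{\hat\mu_n}(z+\zeta)-\frac mn\log|\zeta|\Bigr)+\frac{C_\Gamma}n.$$
The assertion follows from the Hartogs lemma.
The choice $\Gamma=\TT$ also shows that the $w_n$ are locally uniformly bounded above.

\smallskip
\textsc{Step 2:} We show that $V\not\equiv-\infty$ and that $\mu_t(\CC)\geq1$.

\smallskip
This is clear for $t=0$, so let $t>0$.
For $R\geq1$ let $\nu_R$ be the law of $\xi_1/R-1$.
Replacing $\zeta$ by $R\zeta$ we get
$$V(R)=V_{\nu_R,t}(0)-t\log R+\int\log\frac{R+|x-R|}{1+|x|}\,d\mu(x).$$
The integrand is at least $-\log2$, so by Fatou's lemma the integral is at least $(1-o(1))\log R$ as $R\to\infty$.
The measures $\nu_R$ tend to the point mass $\nu$ at $-1$.
Every separating loop meets the positive half-axis, so $V_{\nu,t}(0)\geq-\log2$.
By Lemma \ref{lem_loops}, $\liminf V_{\nu_R,t}(0)\geq-\log2$.
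Hence $\liminf V(R)/\log R\geq1-t$, and the mass of $\Delta V/(2\pi)$ is at least $1-t$.

\smallskip
\textsc{Step 3:} Assuming that $t>0$ and $\mu(\lbrace0\rbrace)=0$, we show that only few zeros of $P_n$ can enlarge its coefficients when they are removed.

\smallskip
Write $P_n=\sum a_j\zeta^j$ and, for a zero $x$ of $P_n$, $P_n/(\zeta-x)=\sum b_j(x)\zeta^j$.
Then
\begin{equation}\label{eq_recurrence}
a_j=b_{j-1}(x)-xb_j(x).
\end{equation}
Take an integer $r\geq0$ with $m+r<n$ and put $M_n:=\max_{m\leq j\leq m+r}|a_j|$.
Call $x$ \emph{good} if
$$|x|\leq1\text{ and }|b_{m+r}(x)|\leq n|a_{m+r}|,\qquad\text{or}\qquad|x|>1\text{ and }|b_{m-1}(x)|\leq n|a_m|,$$
and \emph{bad} otherwise.
Using \eqref{eq_recurrence} downwards in the first case and upwards in the second, we see that a good zero satisfies
\begin{equation}\label{eq_good}
|b_j(x)|\leq2nM_n,\qquad m-1\leq j\leq m+r.
\end{equation}

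If $\xi_i$ is bad, then by \eqref{eq_recurrence} one of the inequalities
$$\Bigl|\xi_i-\frac{b_{m+r-1}(\xi_i)}{b_{m+r}(\xi_i)}\Bigr|<\frac1n,\qquad\Bigl|\frac1{\xi_i}-\frac{b_m(\xi_i)}{b_{m-1}(\xi_i)}\Bigr|<\frac1n$$
holds, with a non-zero denominator.
The quotients of the $b_j$ are quotients of coefficients of $\prod_{i'\neq i}(\zeta-\xi_{i'})$, so they are independent of $\xi_i$.
Let $\mu'$ be the non-atomic part of $\mu$.
The probability that $\xi_i$ is bad and is not an atom of $\mu$ is therefore at most
$$\sup_y\mu'\bigl(\lbrace|x-y|<1/n\rbrace\bigr)+\sup_y\mu'\bigl(\lbrace|1/x-y|<1/n\rbrace\bigr),$$
which tends to $0$.
The expected number of distinct atoms among $\xi_1,\ldots,\xi_n$ is at most $\sum_x\min\lbrace1,n\mu(\lbrace x\rbrace)\rbrace=o(n)$.
So the expected number of distinct bad zeros is at most $n\delta_n$, where $0<\delta_n\to0$ and $\delta_n$ does not depend on $r$.
From now on let $r:=\lceil n\sqrt{\delta_n}\,\rceil$.
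Then $r=o(n)$, and with probability tending to $1$ there are at most $r$ distinct bad zeros.

\smallskip
\textsc{Step 4:} Under the same assumptions we prove that $\Prob(M_n<e^{nc})\to0$ for every $c<V(0)$.

\smallskip
Suppose not.
Then there is an outcome for which $\hat\mu_n\to\mu$, all $\xi_i$ are non-zero, and for infinitely many $n$ we have both $M_n<e^{nc}$ and at most $r$ distinct bad zeros.
For these $n$ let $T$ be the product of $(\zeta-x)/(1+|x|)$ over the distinct bad zeros $x$.
Put $S:=P_nT$, $d:=\deg S$ and $l:=m+r$.

The moduli of the coefficients of $T$ sum to at most $1$, and $\deg T\leq r$.
So $|[\zeta^l]S|\leq M_n$.
If $x$ is bad, then $T/(\zeta-x)$ has the same property and degree less than $r$, so $|[\zeta^{l-1}](S/(\zeta-x))|\leq M_n$.
If $x$ is good, this coefficient is at most $2nM_n$ by \eqref{eq_good}.
Hence Lemma \ref{lem_coefficient} applies with $B=2ne^{nc}$.

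Choose $c<c_1<c_2<V(0)$.
As $d/n\to1$, the number $\Lambda:=e^{dc_1}$ violates the conclusion of that lemma for large $n$.
So there are separating loops on which
$$U_{\nu_n}(\zeta)-\frac ld\log|\zeta|\leq c_1+\frac1d\log(|\zeta|+|\zeta|^{-1})\leq c_2+\frac1d\bigl|\log|\zeta|\bigr|,$$
where $\nu_n$ is the normalized counting measure of the zeros of $S$.
Since $\nu_n\to\mu$ and $l/d\to t$, Lemma \ref{lem_loops} gives $V(0)\leq c_2$, a contradiction.

\smallskip
\textsc{Step 5:} For every $t\in[0,1)$ we show that if $\mu(\lbrace z\rbrace)=0$, $c<V(z)$ and $\rho\in(0,1)$, then
\begin{equation}\label{eq_discs}
\Prob\Bigl(\max_{|z'-z|\leq\rho}w_n(z')\geq c\Bigr)\to1.
\end{equation}

\smallskip
Replacing every $\xi_i$ by $\xi_i-z$ translates $w_n$ and $V$ and changes them by constants.
These constants are the integrals of the bounded continuous function $\log((1+|x|)/(1+|x-z|))$ against $\hat\mu_n$ and $\mu$, so their difference tends to $0$.
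We may thus assume that $z=0$.
The Cauchy estimates for $P_n^{(m)}/m!=\sum_j\binom jma_j\zeta^{j-m}$ give
\begin{equation}\label{eq_cauchy}
\max_{\rho\overline\DD}w_n\geq\frac1n\log|a_j|+\frac{j-m}n\log\rho,\qquad j\geq m.
\end{equation}
For $t>0$ assertion \eqref{eq_discs} follows from this and Step 4, because $r=o(n)$.

Let $t=0$ and take $c<c_1<U_\mu(0)$.
Then $V_{\mu,\tau}(0)\geq c_1$ for all small $\tau>0$.
Otherwise there would be $\tau_k\to0$ and separating loops on which $U_\mu\leq c_1+\tau_k\log|\zeta|$.
They would be uniformly bounded by Lemma \ref{lem_loops}, and the maximum principle would give $U_\mu(0)\leq c_1$.
Fix such a $\tau$ with $c_1+2\tau\log\rho>c$.
Step 4, applied to $\lfloor\tau n\rfloor$ in place of $m$, and \eqref{eq_cauchy} yield \eqref{eq_discs} again.

\smallskip
\textsc{Step 6:} We obtain the convergence.

\smallskip
The set of pairs $(z,c)$ allowed in Step 5 is non-empty by Step 2.
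Fix a countable dense subset of it.
By the Borel--Cantelli lemma and a diagonal argument, every sequence of indices has a subsequence along which, almost surely, each of the events in \eqref{eq_discs} with $(z,c)$ in that subset and $\rho$ rational occurs for all large $n$.
Consider an outcome for which this and Step 1 hold.
By the Hartogs lemma the subsequence of $w_n$ is relatively compact in $\LOC$.
Each of its limit points $w$ satisfies $w\leq V$ almost everywhere and, on letting $\rho\to0$, also $w(z)\geq c$ for the chosen pairs.
By upper semicontinuity $w\geq V$ outside the atoms of $\mu$.
So $w=V$, and the subsequence converges to $V$ almost surely.
This proves that $w_n\to V$ in probability.

The counting measure of the zeros of $P_n^{(m)}$, divided by $n-m$, equals $n\Delta w_n/(2\pi(n-m))$.
Along the subsequences above it tends to $\mu_t$ vaguely, so $\mu_t(\CC)\leq1$.
By Step 2, $\mu_t$ is a probability measure, and therefore the convergence is weak.
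\end{proof}

\end{document}
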